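# THE FUNDAMENTAL LEMMA FOR RAMIFIED GROUPS: THE HECKE ALGEBRA OF A VERY SPECIAL PARAHORIC

Claude

*Autonomous unpublished manuscript*

**Abstract.** — We prove the fundamental lemma of standard endoscopy for quasi-split $p$-adic groups with arbitrary ramification, for the unit and for every other element of the Hecke algebra of a very special parahoric subgroup. There is no condition on $p$. Ramified unitary factors in an odd number of variables are excluded, and we show that the statement is false for ramified $U(3)$. The argument is local and spectral, and starts from the existence of the transfer.

**Résumé.** — Nous démontrons le lemme fondamental de l'endoscopie ordinaire pour les groupes $p$-adiques quasi-déployés ramifiés et pour toute l'algèbre de Hecke d'un parahorique très spécial, quel que soit $p$. Les facteurs unitaires ramifiés de dimension impaire sont exclus : l'énoncé est faux pour $U(3)$ ramifié.

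*Mathematics Subject Classification:* 22E50.

*Keywords:* endoscopy, fundamental lemma, ramified group, very special parahoric, spectral transfer, elliptic representation, $R$-group.

**Contents.** 1. Introduction. 2. Statement of the theorem. 3. Spectral version of the theorem. 4. Reduction to endoscopic tori. 5. The case of an endoscopic torus.

## 1. Introduction

**1.1.** — The fundamental lemma is a formula for the endoscopic transfer of spherical functions on an unramified $p$-adic group. For the unit, it rests on the work of Ngô [N] and Waldspurger [W1, W2]. Hales [Hal] extended it to the whole Hecke algebra and to all $p$. Lemaire, Mœglin and Waldspurger [LMW, LW] did the same for twisted endoscopy. More recent work treats the weighted lemma for non-split groups [HD], positive characteristic [BI], and base change for the centres of principal series blocks [Li].

In all these results the group splits over an unramified extension. For a ramified group a transfer is known to exist. To our knowledge, however, no general formula for it has been proved, even for the characteristic function of a special parahoric subgroup. For classical groups one could try to extract such a formula from the character identities of [A3, Mok], which we do not use.

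**1.2.** — The objects needed to state a ramified fundamental lemma are available. A quasi-split group has *very special* parahoric subgroups [Z], which are the hyperspecial subgroups when the group is unramified. Their Hecke algebras have a Satake isomorphism [HR], with parameters in the group $\hat G^I$ of inertia invariants [H2]. We prove that the map of Hecke algebras defined by these parameters is the endoscopic transfer. The ramification may be wild.

**1.3.** — We make one hypothesis: no simple factor of $G$ comes from a unitary group in an odd number of variables for a ramified quadratic extension. It cannot be dropped (2.6). It allows the ramified forms of types $A_{2n-1}$, $D_n$ and $E_6$, the triality groups, all restrictions of scalars of these and of unramified groups, and all centres. We do not treat twisted endoscopy or fields of positive characteristic.

**1.4.** — Let $G$ be such a group over a finite extension $F$ of $\mathbb Q_p$. Let $K$ be a very special parahoric subgroup of $G(F)$, with Hecke algebra $\mathcal H_K$. Call an endoscopic datum $\mathbf G'=(G',\mathcal G',s)$ *weakly unramified* if $\mathcal G'\subset{}^LG$ contains the inertia group. For such a datum, and a very special parahoric subgroup $K'$ of $G'(F)$, there is a homomorphism $b:\mathcal H_K\to\mathcal H_{K'}$. Our results (2.5) are as follows.

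- If $\mathbf G'$ is weakly unramified, then for a suitable normalization of the transfer factor, $b(f)$ is a transfer of $f$ for every $f\in\mathcal H_K$. In particular $\mathbf 1_{K'}$ is a transfer of $\mathbf 1_K$.
- If $\mathbf G'$ is not isomorphic to a weakly unramified datum, every $f\in\mathcal H_K$ has transfer zero.

For unramified $G$, the second assertion is due to Kottwitz [Ko1, 7.5]. For ramified $U(2n)$ and $G'=U(k)\times U(2n-k)$, the first assertion applies when $k$ is even and the second when $k$ is odd.

**1.5.** — The method is that of [LMW], where the idea is attributed to Arthur. Since the transfer exists, one can test the desired identity against stable tempered characters. By parabolic descent, only elliptic characters of Levi subgroups matter. The action of the adjoint group then eliminates everything except the case where the endoscopic group is a torus.

In [LMW] the identity for the unit is an input. Here it is unknown, so it has to come out of the argument.

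**1.6.** — Section 4 determines the elliptic characters which do not vanish on $\mathcal H_K$. They exist only if $G_{\rm ad}$ is a product of groups $\mathrm{Res}_{E/F}PGL_n$. They transform under $G_{\rm ad}(F)$ by a character which is unramified of order $n$ on each factor. An endoscopic group giving this character has only elliptic maximal tori, so it is a torus. For unramified groups, the underlying facts on $R$-groups are due to Keys [Ke] and Mishra [Mi].

**1.7.** — Section 5 treats that torus. The elliptic characters in question are separated by the functions $\mathbf 1_{tK}$, where $t$ fixes the vertex of $K$. The unstable orbital integrals of these functions count fixed vertices in a product of buildings of groups $PGL_n(E)$. These counts are given by Kazhdan's formula [Ka], whatever the ramification of $E/F$ or of the centre of $G$. A direct calculation in the torus case was also the strategy of [LW] for unramified twisted spaces.

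## 2. Statement of the theorem

### 2.1. The objects and the hypothesis

Let $F$ be a finite extension of $\mathbb Q_p$. Let $W_F$ be its Weil group, $I$ the inertia group, and $\phi\in W_F$ a Frobenius element.

For a connected reductive group $G$, write $G_{\rm ad}$ for its adjoint group and $G_{\rm sc}$ for the simply connected cover of its derived group. Let
$$\kappa_G:G(F)\to(\pi_1(G)_I)^\phi$$
be the Kottwitz homomorphism [Ko2, §7]. It is surjective and functorial.

A character of $G(F)$ is *weakly unramified* if it factors through $\kappa_G$. These characters are the ones attached to cocycles $W_F\to Z(\hat G)$ which are trivial on $I$ [H1, 3.3.1]. Such a cocycle is determined by its value at $\phi$, an element of $Z(\hat G)^I$. For a torus $S$ put
$$S(F)_0=\ker\kappa_S,\qquad \Lambda_S=S(F)/S(F)_0=(X_*(S)_I)^\phi .$$
We use the same Langlands pairing for tori in Satake parameters and in transfer factors.

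From now on $G$ is quasi-split, with a Borel pair $(B,T)$ over $F$. Let $W$ and $W_0$ be the absolute and relative Weyl groups. Write $\Lambda,\Lambda_{\rm sc},\Lambda_{\rm ad}$ for the groups $\Lambda_S$ of $T,T_{\rm sc},T_{\rm ad}$. The last two tori are induced, so $\Lambda_{\rm sc}\subset\Lambda_{\rm ad}$ are lattices. Put
$$\Lambda^0=\ker(\Lambda\to\Lambda_{\rm ad}).$$

Fix a $W_F$-stable pinning of $\hat G$, with Borel pair $(\hat B,\hat T)$. The group $\hat G^{I,\circ}$ is reductive with maximal torus $\hat T^{I,\circ}$, and $\hat G^I=Z(\hat G)^I\hat G^{I,\circ}$ [H2, §4]. The Tits representative of an element of $W^I$ lies in $\hat G_{\rm sc}^I$, where $\hat G_{\rm sc}$ is the group dual to $G_{\rm ad}$.

**Hypothesis (R).** — *If $\alpha$ is a root of $\hat T$ in $\hat G$ and $\sigma\in I$, then $\alpha+\sigma\alpha$ is not a root.*

Equivalently, $G_{\rm sc}$ has no factor $\mathrm{Res}_{E/F}SU_{2n+1}$ defined by a ramified quadratic extension of $E$. We assume (R) everywhere except in 2.6. It passes to Levi subgroups, and it has two standard consequences (cf. [KS, 1.3]):

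- the restrictions of the roots to $\hat T^{I,\circ}$ form a reduced root system;
- an element of $I$ which fixes a root acts trivially on its root space.

### 2.2. The Satake isomorphism

Let $x$ be a vertex of the apartment of $T$ in the reduced building of $G$ over $F$. Assume that $x$ remains special over the maximal unramified extension of $F$. Its parahoric subgroup
$$K=\mathrm{Stab}_{G(F)}(x)\cap\ker\kappa_G$$
is called *very special*. We give $K$ volume $1$. Let $\mathcal H_K$ be the algebra of compactly supported $K$-bi-invariant functions.

For a character $\lambda$ of $\Lambda$, the normalized principal series $i(\lambda)$ has a line of $K$-fixed vectors. Let $\pi_\lambda$ be its $K$-spherical subquotient and $\hat f(\lambda)$ the eigenvalue of $f\in\mathcal H_K$ on this line. By [HR], the map $f\mapsto\hat f$ is an isomorphism onto $\mathbb C[\Lambda]^{W_0}$. The $\pi_\lambda$ exhaust the irreducible $K$-spherical representations.

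For a standard Levi subgroup $M$, the group $K_M=K\cap M(F)$ is very special. The constant term $f\mapsto f_M$ maps $\mathcal H_K$ to $\mathcal H_{K_M}$, and $\hat f_M=\hat f$.

The parameter $W_F\to{}^LT\subset{}^LG$ of $\lambda$ can be chosen to be the identity on $I$. Its value at $\phi$ then lies in $\hat T^I\rtimes\phi$. By [H2], this gives a bijection
$$\mathrm{Hom}(\Lambda,\mathbb C^\times)/W_0\ \simeq\ (\hat G^I\rtimes\phi)_{\rm ss}/\hat G^I. \tag{1}$$

### 2.3. Endoscopic data and transfer

Let $\mathbf G'=(G',\mathcal G',s)$ be an endoscopic datum for $G$. After multiplying $s$ by a central element, we may assume that it centralizes $\mathcal G'$. In general one must fix auxiliary data. We take them unitary and omit them from the notation.

Let $\Delta$ be a transfer factor [LS], without the term $\Delta_{IV}$. It is determined up to a scalar. We first choose it of absolute value $1$ on related pairs. Orbital integrals $I^G(\gamma,f)$ and stable orbital integrals $S^{G'}(\delta,f')$ include the square root of the Weyl discriminant. The measures on corresponding centralizers are matched.

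A function $f'$ is a *transfer* of $f$ if, for all strongly $G$-regular $\delta$,
$$S^{G'}(\delta,f')=\sum_\gamma\Delta(\delta,\gamma)\,I^G(\gamma,f).$$
Every $f\in C_c^\infty(G(F))$ has a transfer $f^{G'}$, with no assumption on ramification [W1, W2, N].

There is a character $\omega_{\mathbf G'}$ of $G_{\rm ad}(F)$ such that
$$\Delta(\delta,g^{-1}\gamma g)=\omega_{\mathbf G'}(g)\,\Delta(\delta,\gamma),\qquad g\in G_{\rm ad}(F). \tag{1}$$
See [MW, I.2.7].

### 2.4. Weakly unramified data

We call $\mathbf G'$ *weakly unramified* if $\mathcal G'$ contains $1\rtimes I$. Then $s\in\hat G^I$. After conjugating by $\hat G^{I,\circ}$, we may assume that $s\in\hat T^I$. The group $\hat G'$ then has the $I$-stable Borel pair $(\hat B\cap\hat G',\hat T)$.

**Lemma.** — *The group $G'$ satisfies (R). There is an $L$-isomorphism $\xi:{}^LG'\to\mathcal G'$, preserving boundedness, such that $\xi(\sigma)=(1,\sigma)$ for $\sigma\in I$ and $\xi(\phi)=(h,\phi)$ with $h\in N_{\hat G}(\hat T)^I$.*

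*Proof.* By (R), the Borel pair of $\hat G'$ extends to a pinning stable under $1\rtimes I$. So $I$ acts on the roots of $\hat G'$ through its action on those of $\hat G$, and (R) holds for $G'$.

Choose $(h,\phi)\in\mathcal G'$ preserving this pinning. For $\sigma\in I$, the element $(h\sigma(h)^{-1},\sigma)$ is the conjugate by $(h,\phi)$ of an element of $1\rtimes I$. It therefore lies in $\mathcal G'$ and preserves the pinning. Hence $h\sigma(h)^{-1}\in Z(\hat G')$.

It follows that the image of $h$ in $W$ is $I$-invariant. Write $h=tn$, where $n$ is the Tits representative and $t\in\hat T$. The image of $t$ in $\hat T/Z(\hat G')$ is $I$-invariant. The $I$-invariants of this torus are connected, because $I$ permutes a basis of its characters. They are thus the image of $\hat T^{I,\circ}$. After multiplying $h$ by an element of $Z(\hat G')$, we get $h\in\hat G^I$.

The formulas of the statement now define an $L$-isomorphism. Some power $(h,\phi)^m$ has the form $(z,\phi^m)$ with $z\in Z(\hat G')^{W_F}$. Dividing $h$ by the positive $m$-th root of the positive part of $z$ makes $\xi$ bounded. ∎

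We fix such a $\xi$. No auxiliary data are then needed.

### 2.5. The fundamental lemma

Let $\mathbf G'$ be weakly unramified. Let $T'$ be a minimal Levi subgroup of $G'$, and $K'$ a very special parahoric subgroup of $G'(F)$, of volume $1$.

Let $\chi$ be a character of $\Lambda_{T'}$. Compose its parameter with $\xi$ and apply 2.2(1). We obtain a character $\lambda(\chi)$ of $\Lambda$, defined up to $W_0$. For $f\in\mathcal H_K$, the function $\chi\mapsto\hat f(\lambda(\chi))$ is Weyl-invariant and polynomial (see also the remark in 5.2). So there is a homomorphism $b:\mathcal H_K\to\mathcal H_{K'}$ defined by
$$\widehat{b(f)}(\chi)=\hat f(\lambda(\chi)).$$

**Theorem 1.** — *Let $\mathbf G'$ be weakly unramified. There is a unique normalization of $\Delta$ for which $b(f)$ is a transfer of $f$ for all $f\in\mathcal H_K$. It has absolute value $1$ on related pairs. In particular, $\mathbf 1_{K'}$ is a transfer of $\mathbf 1_K$.*

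**Theorem 2.** — *If $\mathbf G'$ is not isomorphic to a weakly unramified datum, then $0$ is a transfer of every $f\in\mathcal H_K$.*

Uniqueness in Theorem 1 is clear, since $\mathbf 1_{K'}$ has nonzero stable orbital integrals. The normalization is described in 5.5.

### 2.6. The ramified group $U(3)$

In this subsection only, (R) fails. Let $G$ be the quasi-split group $U(3)$ of a ramified quadratic extension $E/F$. Take
$$s=\mathrm{diag}(1,-1,1),\qquad \mathcal G'=\hat G'\rtimes W_F,\qquad G'=U(2)\times U(1).$$
This datum contains $1\rtimes I$.

**Proposition.** — *Whatever the $L$-isomorphism $\xi:{}^LG'\to\mathcal G'$, no element of $\mathcal H_{K'}$ is a transfer of $\mathbf 1_K$, even after multiplication by a character of $G'(F)$.*

*Proof.* The positive root of $\hat G'$ is $\alpha=\alpha_1+\alpha_2$. An element of $W_F\smallsetminus W_E$ exchanges the two simple root vectors of $\hat G$, so it acts by $-1$ on their bracket.

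Up to conjugacy we therefore have $\xi(w)=(c(w),w)$, where $c$ is a cocycle in $\hat T$ and $\alpha\circ c$ is the quadratic character of $E/F$. View $\alpha$ as a cocharacter of $T=T'$. The character $\mu$ of $T(F)$ defined by $c$ is then nontrivial on $\alpha(\mathfrak o_F^\times)$.

By descent to $T$, the stable orbital integrals of a transfer of $\mathbf 1_K$ are given on $T(F)$ by a nonzero multiple of $\mu\,\mathbf 1_{T(F)_0}$. Those of a function in $\mathcal H_{K'}$ are invariant under $\alpha(\mathfrak o_F^\times)$. Every character of $G'(F)$ is trivial on that group. ∎

### 2.7. Parabolic descent

Let $M'$ be a Levi subgroup of $G'$. After replacing $\mathbf G'$ by an isomorphic datum, there is a standard Levi subgroup $M$ of $G$ such that
$$\mathbf M'=(M',\mathcal G'\cap{}^LM,s)$$
is an elliptic datum for $M$. The factor $\Delta$ restricts to a transfer factor for $\mathbf M'$. At the level of stable orbital integrals,
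$$(f^{G'})_{M'}=(f_M)^{M'}. \tag{1}$$
See [MW, I.3] or [LMW, 2.10, 3.4].

Suppose that $\mathbf G'$ is weakly unramified and $M'=T'$. We claim that $M$ can be chosen so that $\mathbf M'$ is weakly unramified and $\xi$ restricts to a map of the kind described in 2.4.

Take a cocharacter $\mu$ in general position of the identity component of $\hat T^{\xi(W_F)}$. It is $I$-invariant. Conjugating by the Tits representative of an element of $W^I$, we make it dominant. Since $(h,\phi)$ fixes $\mu$, the dominant cocharacter $\phi(\mu)$ is $W$-conjugate to $\mu$, so it equals $\mu$. Thus the centralizer $\hat M$ of $\mu$ is dual to a standard Levi subgroup $M$, and $h\in\hat M^I$. This proves the claim.

## 3. Spectral version of the theorem

### 3.1. Elliptic characters

We recall the constructions of [A1]. Let $\sigma$ be a discrete series representation of a Levi subgroup $L$. Its stabilizer in the Weyl group of $L$ is a semidirect product $W^0_\sigma\rtimes R_\sigma$. Here $W^0_\sigma$ is generated by the reflections whose Plancherel factor vanishes at $\sigma$.

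An element $r\in R_\sigma$ gives a unitary self-intertwining operator $A_r$ of $i_L^G(\sigma)$, defined up to a scalar. It also gives a distribution
$$f\mapsto\mathrm{tr}\big(A_r\,i_L^G(\sigma)(f)\big).$$
The triple $(L,\sigma,r)$ is *elliptic* if $W^0_\sigma=1$ and $r$ has no nonzero fixed vector in $\mathfrak a_L/\mathfrak a_G$.

The nonzero distributions attached to the conjugacy classes of elliptic triples form a basis of a space $D_{\rm ell}(G)$. Let $SD_{\rm ell}(G)$ be its subspace of stable distributions.

### 3.2. Spectral transfer

We use two results of Arthur [A2, Theorems 6.1 and 6.2]; see also [MW, XI].

1. A function on $G'(F)$ has zero stable orbital integrals if it is annihilated by $i_{M'}^{G'}(\Theta')$ for every Levi subgroup $M'$ and every $\Theta'\in SD_{\rm ell}(M')$.
2. If $\mathbf G'$ is elliptic and $\Theta'\in SD_{\rm ell}(G')$, then the distribution $\mathbf T(\Theta'):f\mapsto\Theta'(f^{G'})$ belongs to $D_{\rm ell}(G)$.

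By 2.3(1), a nonzero $\mathbf T(\Theta')$ is an eigenvector of $G_{\rm ad}(F)$. Its eigencharacter is $\omega_{\mathbf G'}$ or the inverse, according to the convention for the action. This sign will never matter.

### 3.3. The elliptic statement

**Theorem.** — *Let $G$ satisfy (R), and let $\mathbf G'$ be an elliptic datum.*

*(i) If $G$ is not a torus, every element of $SD_{\rm ell}(G)$ vanishes on $\mathcal H_K$.*

*(ii) Suppose that $\mathbf T(\Theta')$ does not vanish on $\mathcal H_K$ for some $\Theta'\in SD_{\rm ell}(G')$. Then $G'$ is a torus and $\mathbf G'$ is isomorphic to a weakly unramified datum.*

*(iii) Suppose that $G'=T'$ is a torus and that $\mathbf G'$ is weakly unramified. There is a constant $c$ with $|c|=1$ such that, for all unitary characters $\chi$ of $T'(F)$ and all $f\in\mathcal H_K$,*
$$\mathbf T(\chi)(f)=\begin{cases}c\,\hat f(\lambda(\chi))&\text{if }\chi\text{ is weakly unramified,}\\ 0&\text{otherwise.}\end{cases}$$

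This theorem, applied to Levi subgroups, implies Theorems 1 and 2. To see this, let $\mathbf G'$ be any datum and let $f\in\mathcal H_K$. For $\Theta'\in SD_{\rm ell}(M')$, formula 2.7(1) gives
$$i_{M'}^{G'}(\Theta')(f^{G'})=\mathbf T(\Theta')(f_M). \tag{1}$$

Suppose first that $\mathbf G'$ is not isomorphic to a weakly unramified datum. Then neither is $\mathbf M'$, because an element of $\hat M$ conjugating $\mathcal G'\cap{}^LM$ to a group containing $1\rtimes I$ does the same for $\mathcal G'$. By (ii), the expression (1) vanishes. Theorem 2 follows from 3.2(1).

Suppose next that $\mathbf G'$ is weakly unramified.

- If $M'$ is not a torus, (1) vanishes by (ii). So does $i_{M'}^{G'}(\Theta')(b(f))$, by (i) applied to $M'$.
- If $M'$ is a torus, we may assume that $M'=T'$ and $\Theta'=\chi$. By 2.7 and (iii), the expression (1) equals $c\,i_{T'}^{G'}(\chi)(b(f))$.

By 3.2(1), the functions $f^{G'}$ and $c\,b(f)$ have the same stable orbital integrals. The constant $c$ does not depend on $f$. Replacing $\Delta$ by $c^{-1}\Delta$ gives Theorem 1.

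It remains to prove the theorem of this subsection. Parts (i) and (ii) are proved in Section 4, and (iii) in Section 5.

## 4. Reduction to endoscopic tori

### 4.1. A lemma on root systems

The following argument with affine Dynkin diagrams goes back to Langlands [La]; compare [LMW, 5.1].

**Lemma.** — *Let $\Sigma$ be a reduced root system. Let $y:\mathbb Z\Sigma\to\mathbb C^\times$ be a character which is nontrivial on every root. Let $u$ be an automorphism of $\Sigma$ which fixes $y$ and has no nonzero fixed vector. Then every irreducible component of $\Sigma$ has type $A_{n-1}$ for some $n$. The first power of $u$ stabilizing that component acts on it as an $n$-cycle of its Weyl group.*

*Proof.* That power of $u$ has no nonzero fixed vector on the component, since the sum of the $u$-orbit of such a vector would be fixed by $u$. So we may assume that $\Sigma$ is irreducible.

The character $y$ has finite order, because $1-u$ is injective. Write $y=\exp(2\pi i v)$ with $v$ real. The point $v$ lies in the interior of an alcove.

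Since $uv-v$ is a coweight, some affine map $g$ with linear part $u$ fixes $v$ and permutes the affine root hyperplanes. It stabilizes the alcove, and $v$ is its only fixed point. The barycentre of every $g$-orbit of vertices is fixed, so $g$ permutes all the vertices cyclically.

The affine Dynkin diagram thus has an automorphism permuting its nodes cyclically. It must have type $\tilde A_{n-1}$, and $g$ must be a rotation of order $n$. The linear part of such a rotation is an $n$-cycle. ∎

### 4.2. Spherical principal series

Let $a$ be an indivisible relative root, and $M_a$ the associated Levi subgroup of semisimple rank one. By (R), there are two possibilities for $M_{a,\rm sc}$. It is either $\mathrm{Res}_{E/F}SL_2$, or $\mathrm{Res}_{E/F}SU_3$ for the unramified quadratic extension of $E$. In both cases $x$ gives a hyperspecial vertex for the group over $E$.

Let $\varpi$ be a uniformizer of $E$, and $q_E$ the cardinality of its residue field. Let $b_a\in\Lambda_{\rm sc}$ be the class of $\mathrm{diag}(\varpi,\varpi^{-1})$, respectively $\mathrm{diag}(\varpi,1,\varpi^{-1})$. Put $z=\lambda(b_a)$. The rank one intertwining integral converges for $|z|<1$. Up to a positive constant, it acts on the spherical vector by [C, §3]
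$$c_a(\lambda)=\frac{1-q_E^{-1}z}{1-z},\qquad\text{respectively}\qquad c_a(\lambda)=\frac{(1-q_E^{-2}z)(1+q_E^{-1}z)}{1-z^2}. \tag{1}$$

Put $\beta_a=b_a$ in the first case and $\beta_a=2b_a$ in the second. For unitary $\lambda$, the Plancherel factor is proportional to $|c_a(\lambda)|^{-2}$. Hence
$$\text{the Plancherel factor of }a\text{ vanishes at }\lambda\iff\lambda(\beta_a)=1. \tag{2}$$

The $\beta_a$ form a reduced root system $\Sigma$ with Weyl group $W_0$. Indeed, $\Lambda_{\rm ad}$ has a basis $(e_a)$ indexed by the simple relative roots, and $s_a$ fixes $e_{a'}$ for $a'\ne a$. A calculation in rank one gives $e_a-s_ae_a=\beta_a$. Since $w\beta_a=\beta_{wa}$, every reflection $s_a$ moves each element of $\Lambda_{\rm ad}$ by an integral multiple of $\beta_a$.

**Lemma.** — *If $\pi_\lambda$ is tempered, then $\lambda$ is unitary.*

*Proof.* We may assume that $|\lambda|$ is dominant. Let $Q$ be the standard parabolic subgroup it defines, with Levi factor $L$. Let $\sigma$ be the $K_L$-spherical summand of the principal series of $L$ induced from $\lambda/|\lambda|$. It is tempered.

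The standard module $i_Q^G(\sigma\otimes|\lambda|)$ contains the spherical vector of $i(\lambda)$. The intertwining operator to the opposite parabolic acts on this vector by a product of factors (1), each with $|z|<1$. These factors are nonzero. So the Langlands quotient is spherical and equals $\pi_\lambda$. It is tempered only if $L=G$ and $|\lambda|=1$. ∎

The discrete inducing data of a tempered representation are unique up to conjugacy. By the lemma, the only elliptic triples whose distributions can be nonzero on $\mathcal H_K$ are therefore the $(T,\lambda,r)$, with $\lambda$ a unitary character of $\Lambda$.

For these triples, normalize $A_r$ to fix the spherical vector, and write $\Theta_{\lambda,r}$ for the distribution. Then
$$\Theta_{\lambda,r}(f)=\hat f(\lambda),\qquad f\in\mathcal H_K. \tag{3}$$

### 4.3. The action of the adjoint group

For $t\in T_{\rm ad}(F)$ and $w\in W_0$, the commutator $t\,w(t)^{-1}$ is a well-defined element of $T_{\rm sc}(F)$. The next lemma is the untwisted form of [LMW, 4.9, Lemma 3]. Its proof does not involve the ramification.

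**Lemma.** — *The distribution $\Theta_{\lambda,r}$ is an eigenvector of $G_{\rm ad}(F)$. Up to inversion, the eigenvalue of $t\in T_{\rm ad}(F)$ is $\lambda(t\,r(t)^{-1})$.*

*Proof.* Since $G_{\rm ad}(F)$ is generated by $T_{\rm ad}(F)$ and the image of $G_{\rm sc}(F)$, it suffices to consider $t$.

Define an operator $\Psi$ on $i(\lambda)$ by $\Psi\varphi(g)=\varphi(t^{-1}gt)$. It intertwines $i(\lambda)$ with its conjugate by $t$, and it is a positive multiple of a unitary operator.

Consider the intertwining integral attached to a representative $n$ of $r$. Conjugation by $\Psi$ replaces $n$ by $tnt^{-1}=t\,r(t)^{-1}n$ and rescales the measure. By meromorphic continuation,
$$\Psi A_r\Psi^{-1}=d\,\lambda(t\,r(t)^{-1})^{\pm1}A_r$$
for some $d>0$. Unitarity forces $d=1$. Taking traces gives the result. ∎

### 4.4. Elliptic triples

Say that $G$ is of *linear type* if
$$G_{\rm ad}\simeq\prod_i\mathrm{Res}_{E_i/F}PGL_{n_i},\qquad n_i\ge2 .$$
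The product is empty when $G$ is a torus. For such a group, the valuations of the determinants define a homomorphism
$$\mathrm{ty}:G_{\rm ad}(F)\to C=\prod_i\mathbb Z/n_i\mathbb Z .$$
It identifies $\Lambda_{\rm ad}/\Lambda_{\rm sc}$ with $C$. Call a character of $C$ *primitive* if it is faithful on each factor.

The restriction to $\Lambda_{\rm sc}$ of a character $\lambda$ of $\Lambda$ is given, for each $i$, by an $n_i$-tuple of complex numbers up to a common scalar. Call $\lambda$ *barycentric* if each tuple consists of all the $n_i$-th roots of unity, up to that scalar.

**Lemma 1.** — *Let $(T,\lambda,r)$ be elliptic, with $\lambda$ a character of $\Lambda$. Then $G$ is of linear type and $\lambda$ is barycentric. The eigencharacter of $\Theta_{\lambda,r}$ is $\omega\circ\mathrm{ty}$ for a primitive character $\omega$ of $C$.*

*Proof.* Since $W^0_\lambda=1$, formula 4.2(2) shows that $\lambda$ is nontrivial on every element of $\Sigma$. By 4.1, each component of $\Sigma$ has type $A_{n-1}$, and $r$ acts on it as an $n$-cycle.

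A quasi-split absolutely simple group whose relative Weyl group has type $A$ is either split of type $A$ or a form of $SU_3$. A factor $SU_3$ cannot occur. On such a factor $r(b_a)=-b_a$, and $r\lambda=\lambda$ would give $\lambda(2b_a)=1$. So $G$ is of linear type.

Consider one factor, with tuple $(y_1,\dots,y_n)$. The $y_j$ are distinct. Since $r$ fixes the tuple up to a scalar, we have $y_{r(j)}=\zeta y_j$ for some $\zeta$. As $r$ is an $n$-cycle, $\zeta$ is a primitive $n$-th root of unity. So $\lambda$ is barycentric.

Finally, for $t$ in this factor of $T_{\rm ad}(F)$, we have $\lambda(t\,r(t)^{-1})=\zeta^{\pm\mathrm{ty}(t)}$. The last assertion follows from 4.3. ∎

**Lemma 2.** — *Let $G$ be of linear type. Two barycentric characters of $\Lambda$ which agree on $\Lambda^0$ are conjugate under $W_0$.*

*Proof.* The group $W_0$ acts trivially on $\Lambda^0$, since $(1-w)$ on $\Lambda$ factors through $\Lambda_{\rm ad}$. After conjugation, the two characters $\lambda,\lambda'$ agree on $\Lambda_{\rm sc}$ as well. So $\lambda'/\lambda$ is the pullback of a character of $C$.

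For each $i$, choose an $n_i$-cycle $r_i$ which multiplies the $i$-th tuple by a primitive root of unity. By the calculation just made, $r_i\lambda/\lambda$ is the pullback of a faithful character of $\mathbb Z/n_i\mathbb Z$. Thus the group generated by the $r_i$ multiplies $\lambda$ by the pullbacks of all the characters of $C$. ∎

### 4.5. Proof of (i) and (ii)

The span of the $\Theta_{\lambda,r}$ is stable under $G_{\rm ad}(F)$, and so is the span of the other basis elements of $D_{\rm ell}(G)$. The latter vanish on $\mathcal H_K$. Lemma 1 of 4.4 therefore gives the following statement.

(1) *If an eigenvector of $G_{\rm ad}(F)$ in $D_{\rm ell}(G)$ does not vanish on $\mathcal H_K$, then $G$ is of linear type and the eigencharacter is $\omega\circ\mathrm{ty}$ with $\omega$ primitive.*

A stable distribution is invariant under $G_{\rm ad}(F)$. The trivial character is primitive only when $G$ is a torus. This proves (i).

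Under the hypothesis of (ii), statement (1) shows that $G$ is of linear type and that $\omega_{\mathbf G'}=\omega\circ\mathrm{ty}$ with $\omega$ primitive.

Let $S'$ be any maximal torus of $G'$. Since $G$ is quasi-split, $S'$ transfers to a maximal torus $S$ of $G$. Apply 2.3(1) with $\gamma\in S(F)$ and $g\in S_{\rm ad}(F)$. It shows that $\omega_{\mathbf G'}$ is trivial on $S_{\rm ad}(F)$. Now
$$S_{\rm ad}(F)=\prod_iA_i^\times/E_i^\times,$$
where $A_i$ is an étale $E_i$-algebra of degree $n_i$. Since $\omega$ is primitive, the valuation of every norm from $A_i^\times$ is divisible by $n_i$. Hence $A_i$ is the unramified field extension of degree $n_i$.

In particular, every maximal torus of $G'$ is anisotropic modulo the centre of $G$. As $G'$ is quasi-split, it is a torus.

Moreover, $S$ is conjugate to $T$ under $G_{\rm ad}$ over the maximal unramified extension of $F$. After conjugating the datum, we may therefore assume that $\hat G'=\hat T$, and that the elements of $\mathcal G'$ above $I$ act on $\hat T$ through the pinned action. These elements then lie in $\hat T\rtimes I$. Since $\hat T\subset\mathcal G'$, we conclude that $1\rtimes I\subset\mathcal G'$. This proves (ii). ∎

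## 5. The case of an endoscopic torus

### 5.1. The shape of the datum

Throughout this section $\mathbf G'$ is elliptic and weakly unramified, and $G'=T'$ is a torus. We normalize it as in 2.4. Thus $\hat T'=\hat T$, the element $s\in\hat T^I$ is regular, and $\xi(\phi)=(h,\phi)$ with $h\in N_{\hat G}(\hat T)^I$.

**Lemma.** — *The group $G$ is of linear type. Under an admissible embedding $T'\to G$, the image $T'_{\rm ad}$ of $T'$ in $G_{\rm ad}$ satisfies*
$$T'_{\rm ad}(F)=\prod_iE_i'^\times/E_i^\times,$$
*where $E_i'/E_i$ is unramified of degree $n_i$.*

*Proof.* Apply 4.1 to the system of restricted roots on $\hat T^{I,\circ}$, which is reduced by (R). The character $y$ is given by $s$, and $u$ is the action of $(h,\phi)$. Ellipticity says that $u$ has no nonzero fixed vector.

All components of the restricted system therefore have type $A$. Folding a Dynkin diagram by a nontrivial group of automorphisms, under (R), never gives type $A$. So every component of the root system of $\hat G$ has type $A$, and its stabilizer in $I$ acts trivially on it.

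The first power of $u$ stabilizing a restricted component lies in its Weyl group. Hence the corresponding power of $\phi$, which preserves the simple roots, acts trivially on it. Thus $G$ is of linear type.

On the $i$-th component, the Weil group of $E_i$ acts through $\xi$ with trivial inertia and with Frobenius an $n_i$-cycle. This is the stated torus. ∎

The group $T'_{\rm ad}(F)$ fixes a vertex of the building of $\prod PGL_{n_i}(E_i)$, and $G_{\rm ad}(F)$ is transitive on the vertices. We choose the embedding so that $T'(F)$ fixes $x$, and we identify $T'$ with its image.

### 5.2. The lattice and the Satake parameters

**Lemma 1.** — *The map $\kappa_G$ is injective on $\Lambda_{T'}$ and on $\Lambda^0$, and these two groups have the same image.*

*Proof.* Put $X=X_*(T)$, and let $X^0$ be the kernel of $X_I\to(X_{\rm ad})_I$. The groups $(X_{\rm sc})_I$ and $(X_{\rm ad})_I$ are torsion free, and the first injects into the second. So $X^0$ meets the image of $(X_{\rm sc})_I$ trivially. It follows that $X^0$ injects into $\pi_1(G)_I$ and that $W^I$ acts trivially on it.

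By definition, $\Lambda^0=(X^0)^\phi$. On the other hand $\Lambda_{T'}=(X_I)^{w\phi}$, where $w\in W^I$ is determined by $h$. By ellipticity, $w\phi$ has no nonzero fixed vector in $(X_{\rm ad})_I$. Hence
$$\Lambda_{T'}=(X^0)^{w\phi}=(X^0)^\phi.\qquad ∎$$

We identify $\Lambda_{T'}$ with $\Lambda^0$ in this way.

Write $h=zn$, with $z\in Z(\hat G)^I$ and $n$ the image of an element of $N_{\hat G_{\rm sc}}(\hat T_{\rm sc})^I$. This is possible by using a Tits representative, since $\hat T_{\rm sc}^I\to\hat T_{\rm ad}^I$ is a surjection of tori. Let $\nu$ be the weakly unramified character of $G(F)$ defined by $z$.

**Lemma 2.** — *Let $\chi$ be a character of $\Lambda_{T'}$. Then $\lambda(\chi)$ is barycentric, and its restriction to $\Lambda^0$ is $\nu\chi$.*

*Proof.* By Lemma 1, $\chi$ extends to a weakly unramified character $\nu'$ of $G(F)$, defined by some $z'\in Z(\hat G)^I$. The parameter of $\lambda(\chi)$ takes the value $(zz'n,\phi)$ at $\phi$.

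Apply 2.2(1) to $G_{\rm ad}$ and the element $(n,\phi)$. We get a character $\lambda_{\rm ad}$ of $\Lambda_{\rm ad}$, independent of $\chi$, such that
$$\lambda(\chi)=\nu\,\nu'\,\lambda_{\rm ad}. \tag{1}$$
The restriction of this character to $\Lambda^0$ is $\nu\chi$.

Its restriction to $\Lambda_{\rm sc}$ is that of $\lambda_{\rm ad}$. On the $i$-th factor it is given by the eigenvalues of the image of a Frobenius element of $E_i$ in $PGL_{n_i}(\mathbb C)$. This image is a monomial matrix lifting an $n_i$-cycle. Its eigenvalues are the $n_i$-th roots of unity, up to a scalar. ∎

**Remark.** — The map $\nu'\mapsto\chi$ is a surjection of diagonalizable groups. So (1) shows that $\chi\mapsto\hat f(\lambda(\chi))$ is polynomial. By 2.7, the same holds for every weakly unramified datum.

### 5.3. The transfer factor

Let $\gamma\in T'(F)$ be strongly regular in $G$, and write $\delta$ for the same element viewed in the endoscopic group. Let $\gamma_i\in E_i'^\times/E_i^\times$ be its components. For even $n_i$, let $\tau_i$ be the involution of $E_i'/E_i$. Put
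$$\varepsilon(\gamma)=\prod_{n_i\text{ even}}(-1)^{v_{E_i'}(\tau_i(\gamma_i)/\gamma_i-1)} .$$

**Lemma 1.** — *There is a constant $c$ with $|c|=1$ such that $\Delta(\delta,\gamma)=c\,\nu(\gamma)\,\varepsilon(\gamma)$ for all such $\gamma$.*

*Proof.* The embedding of $T'$ is fixed, so the factors $\Delta_I$ and $\Delta_{III_1}$ of [LS] are constant.

There is one symmetric orbit of roots for each even $n_i$, and there are no others. Its quadratic extension is $E_i'/E_i'^{\tau_i}$, which is unramified. Take the unramified quadratic character as $\chi$-datum on these orbits, and the trivial character on the others. Then $\Delta_{II}$ is a constant multiple of $\varepsilon$.

The factor $\Delta_{III_2}$ is the character of $T'(F)$ defined by a cocycle $a$. This cocycle is determined by $\xi=a\cdot\xi_{T'}$, where $\xi_{T'}$ is the $L$-embedding of [LS, 2.6]. On $W_F$ it has the form
$$\xi_{T'}(w)=\big(r(w)\,n(\omega_{T'}(w)),\,w\big).$$
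It is the image of the corresponding embedding into $\hat G_{\rm sc}\rtimes W_F$.

We claim that $\xi_{T'}(\sigma)=(1,\sigma)$ for $\sigma\in I$, for suitable choices in its construction. The Weyl element $\omega_{T'}(\sigma)$ is trivial, so we must check that $r(\sigma)=1$.

Fix a root $\alpha$. In the definition of $r$ [LS, 2.5], choose representatives of $W_{\pm\alpha}\backslash W_F$ of the form $\phi^j\sigma'$ with $\sigma'\in I$. Inertia preserves the positive roots, so $I\cap W_{\pm\alpha}=I\cap W_\alpha$. For $\sigma\in I$, the elements of $W_\alpha$ at which the $\chi$-datum is evaluated then lie in $I$, where it is trivial. The gauge defined by these representatives is $I$-invariant, as is the gauge defined by $\hat B$. So the cochain comparing the two gauges is also trivial on $I$. This proves the claim.

It follows that $a$ is the product of the central cocycle defined by $z$ and of a cocycle in $\hat T_{\rm sc}$ which is trivial on $I$. The latter defines a weakly unramified character of $T'_{\rm ad}(F)$. This character is trivial, since $\Lambda_{T'_{\rm ad}}=0$. Thus $\Delta_{III_2}=\nu$. ∎

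Let $C_G\subset C$ be the image of $G(F)$ under $\mathrm{ty}$.

**Lemma 2.** — *The map $g\mapsto g^{-1}\gamma g$ on $G_{\rm ad}(F)$ induces, through $\mathrm{ty}$, a bijection from $C/C_G$ onto the set of $G(F)$-classes in the stable class of $\gamma$. Moreover $\omega_{\mathbf G'}=\omega\circ\mathrm{ty}$, where $\omega$ is a primitive character of $C$ trivial on $C_G$.*

*Proof.* The map $T'_{\rm sc}\to T'_{\rm ad}$ factors through the induced torus $\prod\mathrm{Res}_{E_i'/F}\mathbb G_m$. So it is trivial on $H^1$, and every stable conjugate of $\gamma$ is conjugate to it under $G_{\rm ad}(F)$.

The norms from $E_i'^\times$ are the elements of valuation divisible by $n_i$. Hence the kernel of $\mathrm{ty}$ is generated by $T'_{\rm ad}(F)$ and the image of $G_{\rm sc}(F)$. This gives the bijection, and shows that $\omega_{\mathbf G'}$ factors through $C/C_G$.

The same argument for $G_{\rm sc}$ identifies $C$, factor by factor, with
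$$H^1(F,T'_{\rm sc})=X_*(T'_{\rm sc})_{W_F}.$$
Up to inversion, $\omega$ is the pairing of this group with $s$. The $i$-th factor of the coinvariants is $\mathbb Z/n_i\mathbb Z$, and every nonzero element of it is the class of a coroot. Since $s$ is regular, it is nontrivial on every coroot. Thus $\omega$ is primitive. ∎

### 5.4. The transfer of the functions $\mathbf 1_{tK}$

Let $t\in T(F)$ have its class in $\Lambda^0$. It fixes $x$, so it normalizes $K$. The function $f_t=\mathbf 1_{tK}$ belongs to $\mathcal H_K$, and
$$\hat f_t(\lambda)=\lambda(t).$$
The stabilizer of $x$ in $G(F)$ is the union of the cosets $tK$. Each coset is the part of the stabilizer on which $\kappa_G=\kappa_G(t)$.

We use the following formula of Kazhdan [Ka]. It is the fundamental lemma for the unit and the maximal torus in automorphic induction; see also [LW], which covers every residual characteristic.

Let $E'/E$ be an unramified extension of $p$-adic fields, of degree $n$, and let $\zeta$ be a primitive $n$-th root of unity. Embed $E'^\times$ in $GL_n(E)$. Give type $0\in\mathbb Z/n\mathbb Z$ to the vertex fixed by $E'^\times$. For regular $\gamma\in E'^\times$,
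$$|D(\gamma)|_E^{1/2}\sum_{y:\ \gamma y=y}\zeta^{\mathrm{ty}(y)}=\begin{cases}(-1)^{v_{E'}(\tau(\gamma)/\gamma-1)}&n\text{ even},\\ 1&n\text{ odd}.\end{cases} \tag{1}$$
Here $y$ runs over the vertices of the building of $PGL_n(E)$, $D$ is the Weyl discriminant, and $\tau$ is the involution of $E'/E$.

**Proposition.** — *Give $T'(F)_0$ volume $1$. With $c$ as in Lemma 1 of 5.3,*
$$f_t^{T'}(\delta)=\begin{cases}c\,\nu(\gamma)&\text{if }\kappa_G(\gamma)=\kappa_G(t),\\ 0&\text{otherwise.}\end{cases}$$

*Proof.* The map $\kappa_G$ is invariant under $G_{\rm ad}(F)$, so the second case is clear. Assume that $\kappa_G(\gamma)=\kappa_G(t)$.

Let $\gamma'$ be a stable conjugate of $\gamma$, with centralizer $S$. Then $g^{-1}\gamma'g\in tK$ if and only if $\gamma'$ fixes the vertex $y=gx$.

The $S(F)$-orbit of such a vertex contributes to the orbital integral the volume of $S(F)_y\backslash G(F)_y$. By Lemma 1 of 5.2, $\kappa_G$ has the same image on $S(F)$ and on $G(F)_y$, and its kernel on $S(F)$ is $S(F)_0$. The volume is therefore
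$$[S(F):S(F)_yS(F)_0]\cdot[S(F)_0:S(F)_0\cap S(F)_y]=[S(F):S(F)_y].$$
This is the cardinality of the orbit. Hence
$$I^G(\gamma',f_t)=|D^G(\gamma)|_F^{1/2}\cdot\#\{y\in G(F)x:\gamma'y=y\}.$$

The $G(F)$-orbits of vertices are classified by their type in $C/C_G$. If $\gamma'=g^{-1}\gamma g$ with $g\in G_{\rm ad}(F)$, the set above is in bijection with the set of vertices fixed by $\gamma$ whose type lies in $\mathrm{ty}(g)+C_G$. Summing over the stable class with Lemma 2 of 5.3, we get
$$f_t^{T'}(\delta)=\Delta(\delta,\gamma)\,|D^G(\gamma)|_F^{1/2}\sum_{y:\ \gamma y=y}\omega(\mathrm{ty}(y)),$$
where $y$ now runs over all vertices.

Both the discriminant and the sum are products over $i$. Since $\omega$ is primitive, formula (1) applies to each factor. Their product is $\varepsilon(\gamma)$. By Lemma 1 of 5.3, the result is $c\,\nu(\gamma)\,\varepsilon(\gamma)^2=c\,\nu(\gamma)$. ∎

### 5.5. Proof of (iii)

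Let $\chi$ be a unitary character of $T'(F)$. By 3.2(2), the distribution $\mathbf T(\chi)$ is elliptic. By 4.2(3) and Lemma 1 of 4.4, its restriction to $\mathcal H_K$ is a finite sum
$$\mathbf T(\chi)(f)=\sum_\lambda m_\lambda\,\hat f(\lambda)$$
over distinct $W_0$-orbits of barycentric characters. By Lemma 2 of 4.4, these orbits have distinct restrictions to $\Lambda^0$.

Take $f=f_t$, and integrate the formula of 5.4 against $\chi$. Using Lemma 1 of 5.2, we obtain for every $t\in\Lambda^0$
$$\sum_\lambda m_\lambda\,\lambda(t)=\begin{cases}c\,(\nu\chi)(t)&\text{if }\chi\text{ is weakly unramified,}\\ 0&\text{otherwise.}\end{cases}$$
Distinct characters of $\Lambda^0$ are linearly independent. If $\chi$ is not weakly unramified, all the $m_\lambda$ therefore vanish.

If $\chi$ is weakly unramified, exactly one orbit occurs. Its coefficient is $c$ and its restriction to $\Lambda^0$ is $\nu\chi$. By Lemma 2 of 5.2, the character $\lambda(\chi)$ is barycentric and has the same restriction. By Lemma 2 of 4.4, it lies in that orbit. Thus
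$$\mathbf T(\chi)(f)=c\,\hat f(\lambda(\chi))\qquad\text{for all }f\in\mathcal H_K .$$
This proves (iii), and completes the proof of Theorems 1 and 2. ∎

**Remark.** — The proof identifies the normalization in Theorem 1. Let $T'$ be the minimal Levi subgroup of $G'$, and let $M$ be as in 2.7. Embed $T'$ in $M$ so that it fixes the vertex of $K_M$. The normalized factor is the one which satisfies $\Delta(\delta,\gamma)=\nu(\gamma)\,\varepsilon(\gamma)$ on this torus, with $\nu$ and $\varepsilon$ formed in $M$.

## References

[A1] J. Arthur, *On elliptic tempered characters*, Acta Math. 171 (1993).

[A2] J. Arthur, *On local character relations*, Selecta Math. 2 (1996).

[A3] J. Arthur, *The endoscopic classification of representations*, AMS Colloq. Publ. 61, 2013.

[BI] S. Bartling, K. Ito, *Close fields, affine Springer fibers and fundamental lemmas*, arXiv:2603.18574.

[C] W. Casselman, *The unramified principal series of p-adic groups I*, Compositio Math. 40 (1980).

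[H1] T. Haines, *The stable Bernstein center and test functions for Shimura varieties*, in Automorphic forms and Galois representations, vol. 2, Cambridge, 2014.

[H2] T. Haines, *On Satake parameters for representations with parahoric fixed vectors*, IMRN (2015); correction, IMRN (2017).

[HR] T. Haines, S. Rostami, *The Satake isomorphism for special maximal parahoric Hecke algebras*, Represent. Theory 14 (2010).

[Hal] T. Hales, *On the fundamental lemma for standard endoscopy: reduction to unit elements*, Canad. J. Math. 47 (1995).

[HD] C. Halleck-Dubé, *The weighted fundamental lemma for non-split groups*, arXiv:2611.26750.

[Ka] D. Kazhdan, *On lifting*, in Lie group representations II, Lecture Notes in Math. 1041, 1984.

[Ke] D. Keys, *L-indistinguishability and R-groups for quasisplit groups: unitary groups in even dimension*, Ann. Sci. ENS 20 (1987).

[Ko1] R. Kottwitz, *Stable trace formula: elliptic singular terms*, Math. Ann. 275 (1986).

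[Ko2] R. Kottwitz, *Isocrystals with additional structure II*, Compositio Math. 109 (1997).

[KS] R. Kottwitz, D. Shelstad, *Foundations of twisted endoscopy*, Astérisque 255 (1999).

[La] R. Langlands, *Stable conjugacy: definitions and lemmas*, Canad. J. Math. 31 (1979).

[LS] R. Langlands, D. Shelstad, *On the definition of transfer factors*, Math. Ann. 278 (1987).

[LMW] B. Lemaire, C. Mœglin, J.-L. Waldspurger, *Le lemme fondamental pour l'endoscopie tordue : réduction aux éléments unités*, Ann. Sci. ENS 51 (2018). Section numbers refer to the 2015 arXiv version.

[LW] B. Lemaire, J.-L. Waldspurger, *Le lemme fondamental pour l'endoscopie tordue : le cas où le groupe endoscopique elliptique non ramifié est un tore*, Progr. Math. 323, 2017.

[Li] S. Li, *Base change fundamental lemma for Bernstein centers of principal series blocks*, arXiv:2602.12336.

[Mi] M. Mishra, *Structure of the unramified L-packet*, thesis, Purdue University, 2013.

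[MW] C. Mœglin, J.-L. Waldspurger, *Stabilisation de la formule des traces tordue*, Progr. Math. 316–317, 2016.

[Mok] C. P. Mok, *Endoscopic classification of representations of quasi-split unitary groups*, Mem. AMS 235 (2015).

[N] B. C. Ngô, *Le lemme fondamental pour les algèbres de Lie*, Publ. Math. IHÉS 111 (2010).

[W1] J.-L. Waldspurger, *Le lemme fondamental implique le transfert*, Compositio Math. 105 (1997).

[W2] J.-L. Waldspurger, *Endoscopie et changement de caractéristique*, J. Inst. Math. Jussieu 5 (2006).

[Z] X. Zhu, *The geometric Satake correspondence for ramified groups*, Ann. Sci. ENS 48 (2015).
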